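# A Constant-Factor Approximation for Generalized Minimum Manhattan Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ pairs of points in the plane, the generalized minimum Manhattan network problem asks for a shortest axis-parallel network containing a shortest rectilinear path for every pair. Chepoi, Nouioua and Vaxès asked whether it admits a constant-factor approximation. The best previous ratio was $O(\log n)$. We give a deterministic polynomial-time constant-factor approximation, and we show that the natural flow relaxation has constant integrality gap.

## 1. Introduction

A *network* is a finite union of axis-parallel segments in the plane. A *Manhattan path* between $s$ and $t$ is an axis-parallel path of length $\|s-t\|_1$. In the *generalized minimum Manhattan network problem* (GMMN) we are given pairs $(s_1,t_1),\dots,(s_n,t_n)$ of rational points with $s_i\ne t_i$. We seek a network of minimum length, OPT, that contains a Manhattan path for every pair.

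### Previous results

The case in which all pairs of a point set must be connected was introduced by Gudmundsson, Levcopoulos and Narasimhan [11]. It is NP-hard [6] and has a 2-approximation [5]. The case in which all pairs share an endpoint is the rectilinear Steiner arborescence problem, which also has a 2-approximation [15].

Chepoi, Nouioua and Vaxès [5] defined the problem for arbitrary pairs and asked for a constant-factor approximation. The following results were known.

- Das, Fleszar, Kobourov, Spoerhase, Veeramoni and Wolff [7] obtained ratio $(6+\varepsilon)\log n$. They obtained a constant ratio when one vertical line meets the bounding boxes of all pairs.
- Khan, Subramanian and Wiese [13] improved the general ratio to $(4+\varepsilon)\log n$. To our knowledge this is the best previous bound; see also [12].
- Funke and Seybold [9] gave a ratio depending on the number of scales in the input. It is $O(\log n)$ in the worst case.
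- Masumura, Oki and Yamaguchi [14] solved instances with restricted intersection patterns exactly.

Antoniadis et al. [1] list even a ratio of $o(\log n)$ as an open problem.

### New result

**Theorem 1.** *Planar GMMN has a deterministic polynomial-time $4300$-approximation algorithm. The natural flow relaxation of GMMN has integrality gap at most $4300$.*

We have not optimized the constant. The same approximation ratio holds in every normed plane with a polygonal unit ball, regardless of the number of sides (Section 6).

### Approach

Our approach has parallels in the work of Das, Gansner, Kaufmann, Kobourov, Spoerhase and Wolff [8] on the all-pairs problem in higher dimensions. They build a cheap scaffold and *patch* the terminals to it with arborescences, so that the two ends of a pair can be treated separately. They also obtain junctions by intersecting a south–north path with a west–east path, and they bound lengths by integrating piercing numbers over cross-sections. Our proof has steps resembling the first two, and it integrates fractional mass over cross-sections. The combination of arborescences with segments stabbing the bounding boxes in [7] is a further precursor.

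Both [7] and [8] pay again at each level of a recursion. We instead build one scaffold and one patching for all scales at once.

Straight segments that cross every bounding box, as studied in [4, 13], are too expensive to be this scaffold. Consider all dyadic squares of side at least 1 on the diagonal of $[0,N]^2$. One path of length $2N$ connects the lower left corner of every square to its upper right corner. However, for each $k$ one needs $\Omega(N/2^k)$ vertical segments of length at least $2^k$ to cross the squares of side $2^k$. Their total length is $\Omega(N\log N)$.

Our scaffold therefore consists of monotone paths that follow quantiles of a fractional solution. We insert them from large to small, and only into empty regions. Neighbouring paths then have constant fractional mass between them on almost every cross-section, which bounds their total length. The main geometric step shows that a constant number of straight segments per path repairs all missing connections. The patching follows the same principle.

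## 2. Preliminaries

### The relaxation

The *Hanan grid* $\Gamma$ consists of the horizontal and vertical lines through the terminals, restricted to the terminals' bounding box. The following fact is standard [11].

**Lemma 2.** *A feasible network can be converted in polynomial time into a feasible subgraph of $\Gamma$ of no greater length.*

*Proof.* Discard everything outside the bounding box. For consecutive grid abscissae $x'<x''$, choose $x\in(x',x'')$ so that the vertical line at $x$ avoids all segment endpoints and meets the network in as few points as possible, say $k$. The horizontal length in this slab is at least $k(x''-x')$.

Project the part of the slab left of $x$ onto its left boundary, and the part right of $x$ onto its right boundary. Replace the $k$ crossing points by horizontal segments spanning the slab. The length does not increase, terminals stay fixed, and Manhattan paths remain Manhattan paths. Do this for every vertical slab and then for every horizontal slab. ∎

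The *flow relaxation* (cf. [2, 5]) has a variable $z_e\ge0$ for each edge of $\Gamma$ and minimizes $\sum_e |e|z_e$. For each $i$ separately, the capacities $z$ must support a unit flow from $s_i$ to $t_i$ in the part of $\Gamma$ inside their bounding box, with edges oriented towards $t_i$. This linear program has polynomial size.

Fix an optimal solution. Write its value as $\Lambda=\Lambda_{\rm v}+\Lambda_{\rm h}$, the contributions of vertical and horizontal edges. By Lemma 2, $\Lambda\le\mathrm{OPT}$. Flow decomposition gives, for each $i$, a random Manhattan path $\Pi_i$ from $s_i$ to $t_i$, with explicit support of polynomial size, such that
$$\Pr[e\in\Pi_i]\le z_e\qquad\text{for every edge }e.$$

### Cross-sections

Consider a horizontal line, a vertical line, or a line of slope $-1$ that contains no grid vertex. Define a measure on it by placing mass $z_e$ at its intersection with each edge $e$. For any subset $A$ of the line, the mass of $A$ is at least $\Pr[\Pi_i\text{ meets }A]$. Writing $\mu(\cdot)$ for the total mass of a line, we have
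$$\int\mu(y=\tau)\,d\tau=\Lambda_{\rm v},\qquad \int\mu(x=\tau)\,d\tau=\Lambda_{\rm h},\qquad \int\mu(x+y=\tau)\,d\tau=\Lambda. \tag{1}$$

Given a measure on a line, call a point $p$ of an interval $I$ *$\gamma$-central in $I$* if both $I\cap(-\infty,p]$ and $I\cap[p,\infty)$ have mass at least $\gamma$.

**Lemma 3.** *Let a line have total mass $\mu$, and let $\gamma>0$. Suppose that $p_k$ is $\gamma$-central in $I_k$ for $k=1,\dots,m$, and that $p_j\notin I_k$ whenever $j<k$. Then $m\le 2\mu/\gamma$.*

*Proof.* Assume $m\ge1$. The points are distinct and divide the line into $m+1$ closed intervals. The two unbounded ones have mass at least $\gamma$. A bounded one has endpoints $p_j,p_k$ with $j<k$. Since $p_j\notin I_k$, it contains one of the two parts of $I_k$, so it too has mass at least $\gamma$. Every point of the line lies in at most two of these intervals. Hence $(m+1)\gamma\le2\mu$. ∎

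### Staircases

Write $p\le q$ for coordinatewise order, and $R(p,q)$ for the closed rectangle with these corners. A *staircase* is a path of finitely many segments, each going up or right. A single point counts as a staircase. For a staircase $P$, let $X(P)$ and $Y(P)$ be its projections on the two axes. Its *width* is $w(P)=|X(P)|$ and its *height* is $h(P)=|Y(P)|$.

A *vertical crossing* of a rectangle is a staircase inside it from the bottom side to the top side. A *horizontal crossing* is a staircase inside it from the left side to the right side. Every vertical crossing meets every horizontal crossing of the same rectangle. This also holds for degenerate rectangles.

## 3. Reduction to scaffold and patching

After swapping endpoints where necessary, the pairs split into two classes: those with $s_i\le t_i$, and those that satisfy this after a reflection. We treat the classes separately, using the same fractional solution. From here through Section 5, assume $s_i\le t_i$ for all $i$, and write
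$$R_i=R(s_i,t_i)=I_i\times J_i,\qquad J_i=[c_i,d_i],\qquad \ell_i=\|t_i-s_i\|_1 .$$

**Proposition 4 (scaffold).** *In polynomial time one can construct a network of length at most $1410\Lambda_{\rm v}+12\Lambda_{\rm h}$ that contains a vertical crossing of every $R_i$ of positive height.*

**Proposition 5 (patching).** *In polynomial time one can construct a network of length at most $364\Lambda$ that contains, for every $i$, a staircase starting at $s_i$ of length at least $\ell_i$.*

The staircase in Proposition 5 need not stay in $R_i$.

*Proof of Theorem 1 from the propositions.* Take the union of four networks:

- the network of Proposition 4;
- its counterpart with the axes exchanged, which provides horizontal crossings;
- the network of Proposition 5;
- its counterpart under rotation by $180^\circ$, which provides a staircase of length at least $\ell_i$ ending at each $t_i$.

The union has length at most $(1422+2\cdot364)\Lambda=2150\Lambda$.

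If $R_i$ is a segment, its crossing in the long direction is the required path. Otherwise the union contains a vertical crossing $V$ and a horizontal crossing $W$ of $R_i$. Choose $p\in V\cap W$. The parts of $V$ and $W$ up to $p$ are a vertical and a horizontal crossing of $R(s_i,p)$.

Follow the patching staircase from $s_i$ until it first reaches the top or right side of $R(s_i,p)$. It does so because its length is at least $\ell_i\ge\|p-s_i\|_1$. If it reaches the top side, it forms a vertical crossing of $R(s_i,p)$ and meets the part of $W$ up to $p$. If it reaches the right side, it forms a horizontal crossing and meets the part of $V$ up to $p$. Either way, the union contains a staircase from $s_i$ to $p$. Symmetrically, it contains one from $p$ to $t_i$. Together they form a Manhattan path.

The two classes of pairs cost at most $4300\Lambda\le4300\,\mathrm{OPT}$ in total. Lemma 2 moves the result into $\Gamma$, which proves the bound on the integrality gap. ∎

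## 4. The scaffold

This section proves Proposition 4. Rectangles of height zero are ignored.

### 4.1 A staircase through the middle of a flow

**Lemma 6.** *Let $[u,v]\subseteq J_i$ with $u<v$. In polynomial time one can find a vertical crossing $P$ of $I_i\times[u,v]$ with the following properties.*

*(a) For all but finitely many $y\in[u,v]$, the staircase $P$ meets $I_i\times\{y\}$ in a single point, which is $\frac13$-central in that interval.*

*(b) For all but finitely many $x\in X(P)$, the staircase $P$ meets $\{x\}\times[u,v]$ in a single point, which is $\frac16$-central in that interval.*

*All segments of $P$ lie on grid lines.*

*Proof.* For a non-grid height $y\in(u,v)$, let $\xi(y)\in I_i$ be the abscissa of $\Pi_i$ at height $y$. Define the quantiles
$$q_\theta(y)=\min\{x:\Pr[\xi(y)\le x]\ge\theta\}.$$
They are nondecreasing in both $\theta$ and $y$, and constant between consecutive grid heights. We write $y+$ and $y-$ for one-sided limits. Put
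$$\alpha=q_{2/3}(u+),\qquad \beta=q_{1/3}(v-),\qquad f(y)=\max\{\alpha,\min\{\beta,q_{1/2}(y)\}\}.$$
The function $f$ is a nondecreasing step function. Let $P$ be the staircase from height $u$ to height $v$ that follows $x=f(y)$, with the jumps filled by horizontal segments.

(a) Since $\alpha\le q_{2/3}(y)$ and $\beta\ge q_{1/3}(y)$, we have $q_{1/3}(y)\le f(y)\le q_{2/3}(y)$. So each of the events $\xi(y)\le f(y)$ and $\xi(y)\ge f(y)$ has probability at least $1/3$.

(b) If $\alpha\ge\beta$, then $P$ is vertical and there is nothing to prove. Otherwise $X(P)=[\alpha,\beta]$. Take a non-grid abscissa $x\in(\alpha,\beta)$. The staircase $P$ crosses the vertical line at $x$ at a single height $y^*\in(u,v)$, and
$$q_{1/2}(y^*-)<x<q_{1/2}(y^*+).$$
Let $\eta$ be the height at which $\Pi_i$ crosses this line. For non-grid $y\in(u,v)$, we have $\eta<y$ exactly when $\xi(y)>x$. Therefore
$$\Pr[\eta\le y^*]=\Pr[\xi(y^*+)>x]\ge\tfrac12,\qquad \Pr[\eta\le u]=\Pr[\xi(u+)>x]\le\tfrac13,$$
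$$\Pr[\eta\ge y^*]=\Pr[\xi(y^*-)<x]\ge\tfrac12,\qquad \Pr[\eta\ge v]=\Pr[\xi(v-)<x]\le\tfrac13 .$$
So $\eta$ lies in each of $[u,y^*]$ and $[y^*,v]$ with probability at least $1/6$. ∎

### 4.2 Choosing the spines

We construct a sequence of staircases called *spines*. A *probe* consists of an index $i$ and a nonempty open interval $U\subseteq J_i$. Its *window* is $I_i\times U$ and its *size* is $|U|$.

Initially a queue contains the *main probe* $(i,(c_i,d_i))$ of every rectangle. While the queue is nonempty, remove a probe $(i,U)$ of largest size and do the following.

1. If no existing spine meets the window, create one as follows. Let $J$ be the closed middle third of $U$. Among all indices $j$ with $J\subseteq J_j$ and $I_j\subseteq I_i$, choose one minimizing $|I_j|$. (The index $i$ is a candidate.) The new spine is the crossing of $I_j\times J$ given by Lemma 6.

2. Some spine now meets the window. The earliest-created such spine $P$ is the *witness* of the probe.

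3. Suppose that this is a main probe and that $I_i$ lies in the interior of $X(P)$. Let $[y^-,y^+]$ be the range of heights of $P\cap(I_i\times\mathbb R)$.
   - If $y^+<d_i$, enqueue the *upper probe* $\big(i,(y^+,\frac{y^++d_i}{2})\big)$.
   - If $y^->c_i$, enqueue the *lower probe* $\big(i,(\frac{c_i+y^-}{2},y^-)\big)$.

In step 3 we have $y^+>c_i$ and $y^-<d_i$, because $P$ meets the main window. So the new windows lie inside the main window, and probes are processed in nonincreasing order of size.

There are at most $3n$ probes. The numbers $y^\pm$ are heights of horizontal segments of $P$, hence grid heights. The procedure therefore runs in polynomial time.

The spines have three properties.

**(S1)** *The witness of a probe of size $\sigma$ has height at least $\sigma/3$.*

It was created by this probe or by an earlier one, whose size was at least $\sigma$.

**(S2)** *If $Q$ is created after $P$, with $Y(Q)=[u,v]$ and $h=v-u$, then $P$ is disjoint from $X(Q)\times(u-h,v+h)$.*

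This set lies in the window that was empty when $Q$ was created.

**(S3)** *If $Y(Q)\subseteq J_k$ for a spine $Q$ and an index $k$, then $I_k$ is not contained in the interior of $X(Q)$.*

Otherwise $k$ would have been a better choice than $j$ in step 1, since $X(Q)\subseteq I_j$.

**Lemma 7.** *The spines satisfy $\sum_P h(P)\le6\Lambda_{\rm v}$ and $\sum_P w(P)\le12\Lambda_{\rm h}$.*

*Proof.* Fix a height $\tau$, avoiding finitely many exceptions. List the spines meeting the line $y=\tau$ in order of creation. By Lemma 6(a), each meets the line in a point that is $\frac13$-central in the cross-section of its box $I_j\times J$. No earlier spine meets that box. By Lemma 3, there are at most $6\mu(y=\tau)$ such spines. Integrating over $\tau$ and using (1) gives the first bound. The second follows in the same way from Lemma 6(b), using vertical lines. ∎

### 4.3 Adding vertical segments

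Once all spines are chosen, we give each spine $Q$ at most six vertical segments, called *bars*. Write $Y(Q)=[u,v]$ and $h=v-u$, and put
$$Z(Q)=[u-6h,\;v+6h].$$
Every bar of $Q$ has the form $\{x\}\times Z(Q)$, and so has length $13h$.

- Place a bar at each endpoint $x$ of $X(Q)$. These bars are the *posts* of $Q$.
- From the lower endpoint of each post, shoot a closed horizontal ray to the right. If it meets a spine of height at least $3h$, place a bar at the abscissa of the first such point. Spines of smaller height are ignored.
- From the upper endpoint of each post, shoot a ray to the left and apply the same rule.

To *triple* a bar is to extend it at each end by its own length. The scaffold is the union of all spines and all tripled bars. By Lemma 7, its length is at most
$$\sum_Q\big(w(Q)+h(Q)+6\cdot39\,h(Q)\big)\le 12\Lambda_{\rm h}+235\cdot6\Lambda_{\rm v}=12\Lambda_{\rm h}+1410\Lambda_{\rm v}.$$

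### 4.4 Every rectangle is crossed

Fix $R=R_i=[a,b]\times[c,d]$, and put $H=d-c$ and $m=(c+d)/2$. If a tripled bar contains a vertical crossing of $R$, we are done. Assume that none does. This has two consequences.

**(B1)** Every bar that meets $R$ has length less than $H$.

**(B2)** Every bar that meets the top side of $R$ has its lower endpoint strictly above height $m$. Every bar that meets the bottom side has its upper endpoint strictly below height $m$.

Let $P$ be the witness of the main probe of $R$. By (S1), $h(P)\ge H/3$. By the choice of the witness,
$$\text{every other spine meeting }[a,b]\times(c,d)\text{ is created after }P. \tag{2}$$

If an endpoint of $X(P)$ lay in $[a,b]$, the corresponding post would meet $R$ and have length $13h(P)>H$, contrary to (B1). Since $X(P)$ meets $[a,b]$, it follows that $[a,b]$ lies in the interior of $X(P)$. Thus step 3 applies to this probe. The part of $P$ in the strip $[a,b]\times\mathbb R$ is a staircase from $(a,y^-)$ to $(b,y^+)$.

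**Lemma 8.** *If $y^+<d$, then some bar meets the top side of $R$ and contains a point of $P\cap R$ of height greater than $m$.*

*Proof.* Call a spine $Q$ *useful* if it has a post with abscissa in $[a,b]$ and $Z(Q)\supseteq[y^+,d]$.

*Step 1: a useful spine exists.* Put $\delta=d-y^+$. Let $Q$ be the witness of the upper probe, with $Y(Q)=[u,v]$ and $h=v-u$. It contains a point $(x,y)$ with
$$a\le x\le b,\qquad y^+<y<y^++\delta/2.$$
By the definition of $y^+$, we have $Q\ne P$. So $Q$ is created after $P$, by (2). By (S1), $h\ge\delta/6$, and hence
$$Z(Q)\supseteq[y-\delta,y+\delta]\supseteq[y^+,d].$$

Suppose that neither endpoint of $X(Q)$ lies in $[a,b]$. Then $[a,b]$ lies in the interior of $X(Q)$. Applying (S2) to the point $(b,y^+)\in P$ gives $y^+\notin(u-h,v+h)$. Since $y^+<y\le v$, this means $y^+\le u-h$. Consequently
$$h\le u-y^+\le y-y^+<\delta/2,\qquad v=u+h<y^++\delta=d .$$
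Also $u>y^+>c$. Thus $Y(Q)\subseteq[c,d]$, contradicting (S3). So $Q$ is useful.

*Step 2: a tallest useful spine supplies the bar.* Now let $Q$ be a useful spine of maximum height. Take a post of $Q$ with abscissa $x\in[a,b]$, and let $(x,y_0)$ be its lower endpoint. The post meets the top side of $R$. By usefulness, (B2) and (B1),
$$m<y_0\le y^+,\qquad 13h(Q)<H\le3h(P).$$
In particular, $h(P)\ge3h(Q)$.

If the post meets $P$, it does so at a height in $[y_0,y^+]$, and it is the required bar.

Suppose it does not. The staircase $P$ has a point with abscissa $x$. This point has height at most $y^+$ and is not on the post, so it lies below $(x,y_0)$. From there $P$ continues to $(b,y^+)$. Hence $P$ contains a point $(x',y_0)$ with $x<x'\le b$.

Since $h(P)\ge3h(Q)$, the ray shot to the right from $(x,y_0)$ stops at a point $(x'',y_0)$ with $x\le x''\le x'$. This point lies on a spine $Q'$ with $h(Q')\ge3h(Q)$. If $Q'=P$, then $\{x''\}\times Z(Q)$ is the required bar.

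It remains to exclude $Q'\ne P$. In that case $Q'$ is created after $P$ by (2), since $c<y_0<d$. We have $y_0\in Y(Q')$ and $(x',y_0)\in P$, so (S2) gives $x'\notin X(Q')$. On the other hand, $x''\in X(Q')$ and $x''\le x'$. So the right endpoint of $X(Q')$ lies in $[x'',x')\subseteq[a,b]$. Moreover,
$$Z(Q')\supseteq[y_0,\,y_0+6h(Q')]\supseteq[y_0,\,y_0+13h(Q)]=Z(Q).$$
Thus $Q'$ is useful and taller than $Q$, a contradiction. ∎

The rules for upper and lower probes, the rules for bars, and all the properties used in this proof are symmetric under rotation by $180^\circ$. So if $y^->c$, some bar meets the bottom side of $R$ and contains a point of $P\cap R$ of height less than $m$.

Define $p^+\in P\cap R$ as follows. If $y^+<d$, take the point given by Lemma 8. Otherwise $y^-<d\le y^+$, and we take a point of $P$ on the top side of $R$. In both cases $p^+$ has height greater than $m$, and the scaffold contains the vertical segment from $p^+$ to the top side. Define $p^-$ symmetrically, with height less than $m$.

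Since $p^-$ is lower than $p^+$, it precedes $p^+$ on $P$. The part of $P$ between them lies in $R(p^-,p^+)\subseteq R$. Go vertically from the bottom side to $p^-$, along $P$ to $p^+$, and vertically to the top side. This is a vertical crossing of $R$, and Proposition 4 is proved. ∎

## 5. The patching

This section proves Proposition 5. We select staircases, called *stems*, by a directed form of farthest-first traversal [10]. We bound their length on lines of slope $-1$, as in the analysis of arborescences by Rao et al. [15].

### 5.1 Median staircases

For $0\le r\le\ell_i$, consider the point of $\Pi_i$ at distance $r$ from $s_i$. It lies on the segment
$$D_i(r)=\{p\ge s_i:\|p-s_i\|_1=r\}.$$
Let $m_i(r)$ be the point of $D_i(r)$ whose abscissa is the lower median of the abscissa of this random point.

As $r$ grows, $m_i(r)$ traces a staircase from $s_i$. To see this, note that on each path in the support of $\Pi_i$, the abscissa is a continuous piecewise linear function of $r$ with slopes $0$ and $1$. The lower median is the minimum, over sets of support paths of total probability at least $1/2$, of the maximum abscissa in the set. So it is a function of the same kind.

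This *median staircase* lies in the union of the support paths, hence in $\Gamma$, and can be computed in polynomial time. For all but finitely many $r$, the point $m_i(r)$ is $\frac12$-central in $D_i(r)$.

### 5.2 Choosing the stems

Start with no stems, and maintain the values
$$\rho_i=\min\Big(\{\ell_i\}\cup\{\|p-s_i\|_1:\ p\ge s_i,\ p\text{ lies on an existing stem}\}\Big).$$
While some $\rho_i$ is positive, choose $i$ maximizing $\rho_i$. Create a stem consisting of the initial part of length $\rho_i$ of the median staircase of $i$.

This makes $\rho_i$ zero, and no value ever increases. So there are at most $n$ stems, and at the end every $s_i$ lies on a stem. Each $\rho_i$ is always a distance between grid vertices, so the procedure runs in polynomial time. Write $L(M)$ for the length of a stem $M$.

**Lemma 9.**

*(a) The stems satisfy $\sum_M L(M)\le4\Lambda$.*

*(b) For every $i$ and every $r$ with $0<r\le\ell_i$, some stem of length at least $r$ contains a point $q\ge s_i$ with $\|q-s_i\|_1<r$.*

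*Proof.* (a) If a stem $M$ is created for index $i$, then no earlier stem meets $D_i(r)$ for any $r<L(M)$. So for all but finitely many $\tau$, Lemma 3 applies with $\gamma=1/2$ to the stems meeting the line $x+y=\tau$, taken in order of creation. There are at most $4\mu(x+y=\tau)$ of them. The function $x+y$ increases at unit speed along a staircase. Integrating over $\tau$ and using (1) proves the claim.

(b) Consider the first moment at which $\max_j\rho_j<r$. All stems created so far have length at least $r$. Since $\rho_i<r\le\ell_i$, one of them contains the required point. ∎

### 5.3 Linking the stems

For a stem $M$ with starting point $o$ and length $L$, define two squares:
$$B(M)=o+[-5L,5L]^2,\qquad \Omega(M)=o+[-10L,10L]^2 .$$
Let $\widehat M$ be $M$ followed by a vertical segment up to the top side of $\Omega(M)$. Its length is at most $11L$.

Call a stem $M'$ a *superior* of $M$ if $L(M')\ge5L$ and $M'$ meets $\Omega(M)$. Every point of $\Omega(M)$ is then within $\ell_\infty$-distance $L(M')+20L\le5L(M')$ of the starting point of $M'$. Hence
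$$\Omega(M)\subseteq B(M'). \tag{3}$$
The staircase $\widehat{M'}$ ends outside $B(M')$, so it leaves $\Omega(M)$. Its last point in $\Omega(M)$, called its *exit*, lies on the top or right side of $\Omega(M)$.

Among the exits of all superiors of $M$, select the rightmost one on the top side and the highest one on the right side, when they exist. These at most two points are the *gates* of $M$. For every exit $e$ there is a gate $g\ge e$.

The patching network contains, for every stem $M$:

- the staircase $\widehat M$;
- for each gate of $M$, the full horizontal and vertical chords of $\Omega(M)$ through that gate. (A chord may be a side of the square.)

By Lemma 9(a), its length is at most
$$\sum_M(11+4\cdot20)\,L(M)\le364\Lambda .$$

### 5.4 Every terminal has a long staircase

Fix $i$ and put $s=s_i$. Say that $s$ is *attached* to a stem $M$ if $s\in B(M)$ and the network contains a staircase from $s$ to a point of $\widehat M$. The point $s$ lies on some stem, and is attached to that stem. Let $M$ be a longest stem to which $s$ is attached, and put $L=L(M)$.

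Going from $s$ to $\widehat M$ and then along $\widehat M$ gives a staircase $E$ from $s$ to the top side of $\Omega(M)$. Since $s\in B(M)$, the length of $E$ is at least $5L$. It therefore suffices to show that $5L\ge\ell_i$.

Suppose that $5L<\ell_i$. By Lemma 9(b), some stem $M'$ of length at least $5L$ contains a point $q\ge s$ with $\|q-s\|_1<5L$. Then $q\in\Omega(M)$, so $M'$ is a superior of $M$. Its exit $e$ satisfies $e\ge q\ge s$. Hence $M$ has a gate $g\ge s$. This gate lies on $\widehat{M''}$ for some superior $M''$ of $M$.

The staircase $E$ starts at $s$ and reaches a height at least that of $g$. So it meets the top or right side of $R(s,g)$. Both of these sides lie on the chords through $g$, because $R(s,g)\subseteq\Omega(M)$. The network therefore contains a staircase from $s$ to $g$.

By (3), $s\in\Omega(M)\subseteq B(M'')$. So $s$ is attached to $M''$. Since $L(M'')\ge5L>L$, this contradicts the choice of $M$. Proposition 5 is proved, and with it Theorem 1. ∎

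## 6. Polygonal norms

Let the unit ball of a norm be a centrally symmetric polygon with vertices $b_1,\dots,b_m,-b_1,\dots,-b_m$ in cyclic order, and put $b_{m+1}=-b_1$. A network may now use segments parallel to any $b_k$, and lengths are measured in this norm. It must contain a path of length $\|t_i-s_i\|$ for each given pair.

Catusse, Chepoi, Nouioua and Vaxès [3] gave a 2.5-approximation for the all-pairs case. Their decomposition by directions extends our result to this setting.

**Corollary 10.** *For arbitrary pairs, this problem has a polynomial-time $4300$-approximation, even when the polygon (with rational vertices) is part of the input.*

*Proof.* Assign each pair to an index $k\in\{1,\dots,m\}$ such that, after possibly swapping its endpoints, $t_i-s_i$ lies in the cone spanned by $b_k$ and $b_{k+1}$. The linear functional equal to $1$ at $b_k$ and $b_{k+1}$ is less than $1$ at every other vertex. So the admissible shortest paths for this pair are exactly the paths that move only in directions $b_k$ and $b_{k+1}$.

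The linear map taking these two vectors to the standard basis turns class $k$ into a GMMN instance with $s_i\le t_i$, and it preserves lengths in these two directions. Section 3 solves this instance within a factor $2150$ of its optimum $\mathrm{OPT}_k$.

The segments of an optimal network parallel to $b_k$ or $b_{k+1}$ form a feasible solution for class $k$. Each segment is counted for two classes, so $\sum_k\mathrm{OPT}_k\le2\,\mathrm{OPT}$. The union of the $m$ solutions has length at most $4300\,\mathrm{OPT}$. ∎

Our argument relies on planarity, because vertical and horizontal crossings must meet. It does not address higher dimensions, nor whether planar GMMN has an approximation scheme.
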